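\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{\emph{\roman{enumi})}}
\numberwithin{equation}{section}

\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
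\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}

\begin{document}

\title[Representation zeta functions in positive characteristic]{Rationality of representation zeta functions over local fields of large positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20E18; Secondary 20C15, 20G25, 22E35, 13B40}

\begin{abstract}
Let $G\leq\GL_n$ be an algebraic group over a non-archimedean local field $F$ whose residue characteristic $p$ is large in terms of $n$ and the degrees of the equations of $G$. We prove that every FAb compact open subgroup of $G(F)$ has a virtually rational representation zeta function. This carries the theorem of Jaikin-Zapirain and of Stasinski and Zordan over to positive characteristic and answers a question of Larsen and Lubotzky for large $p$. For a group scheme $\bG$ over $\Z$, we also prove that the complex group algebra of $\bG(\fo/\fp^{\ell})$ depends only on $\ell$ and the residue field of the valuation ring $\fo$, once $p$ exceeds a bound which is independent of $\ell$. For $\GL_n$, this is a conjecture of Onn in all but finitely many characteristics.
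\end{abstract}

\maketitle

\section{Introduction}

For a profinite group $H$, let $\Irr(H)$ be the set of its continuous irreducible complex characters and let $r_j(H)$ be the number of those of degree $j$. When all these numbers are finite, $H$ is called \emph{representation rigid}, and its \emph{representation zeta function} is the Dirichlet series
\[
\zeta_H(s)=\sum_{j\geq1}r_j(H)j^{-s}.
\]
The series is \emph{virtually rational in $p^{-s}$} if it equals a finite sum $\sum_i n_i^{-s}f_i(p^{-s})$, where $n_i\in\N$ and the $f_i$ are rational power series over $\Q$. The group $H$ is \emph{FAb} if $U/\overline{[U,U]}$ is finite for each open subgroup $U$.

Jaikin-Zapirain \cite{JZ} proved that $\zeta_H(s)$ is virtually rational when $H$ is FAb compact $p$-adic analytic and $p>2$, and Stasinski and Zordan \cite{SZ} proved this for every $p$. Their theorem applies in particular to the FAb compact open subgroups of algebraic groups over local fields of characteristic zero. The corresponding question in characteristic $p$ was raised by Larsen and Lubotzky \cite[Problem~6.2]{LL}, and again in \cite[Section~1.3]{SZ}. Neither proof carries over: the first needs the Kirillov orbit method, and the second needs a parametrisation of all open subgroups by boundedly many generators. To our knowledge, the positive answers obtained so far rest on explicit computations of character degrees, as for $\SL_2(\F_q[[t]])$ with $q$ odd \cite[Theorem~7.5]{JZ} and for $\SL_3$ and $\mathrm{SU}_3$ with $p>3$, treated by Onn, Prasad and Singla \cite{OPS}.

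Throughout, $F$ is a non-archimedean local field with valuation ring $\fo$, maximal ideal $\fp=\varpi\fo$ and residue field $k$ of order $q$ and characteristic $p$. A related problem is to decide how the character degrees of $\bG(\fo/\fp^\ell)$ depend on $\fo$, for a group scheme $\bG$. For $\bG=\GL_n$, a conjecture of Onn \cite[Conjecture~1.3]{Onn} predicts that they depend only on $q$ and $\ell$; see also \cite[Conjecture~1.6]{AKOV2}. This is known for $\ell=2$ (see \cite{Singla}, and \cite{SV} for reductive groups), for $n=2$ \cite{Onn}, and for $n=3$ and $p>3$ \cite{OPS}. The closest general result is due to Hadas \cite{Hadas}. He showed that the groups of points of a smooth linear group scheme over $\F_q[t]/(t^\ell)$ and over the Witt vectors of length $\ell$ have isomorphic group algebras if $p$ exceeds a bound depending on $\bG$ \emph{and on $\ell$}. Because of the dependence on $\ell$, this does not determine $\zeta_{\bG(\F_q[[t]])}(s)$ for any $q$. A bound independent of $\ell$ was known for the number of conjugacy classes of Chevalley groups \cite{BDOP}.

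\subsection{Main results and consequences}
We solve both problems for large $p$. Say that a smooth algebraic $F$-subgroup $G\leq\GL_n$ is \emph{defined in degree $D$} if $G(\overline F)$ is the zero set in $\GL_n(\overline F)$ of a collection of polynomials over $F$ of degree at most $D$ in the matrix entries.

\begin{thm}\label{thm:main}
For all $n,D\in\N$ there is an $M$ with the following property. Let $F$ be a local field, of any characteristic, with $p>M$. Let $G\leq\GL_n$ be defined in degree $D$ over $F$, and let $H$ be a compact open subgroup of $G(F)$. Then $H$ is FAb if and only if $\Lie G$ is perfect. In that case $H$ is representation rigid and $\zeta_H(s)$ is virtually rational in $p^{-s}$, and it is rational in $p^{-s}$ if $H$ is pro-$p$.
\end{thm}

\begin{cor}\label{cor:main}
For every $d$ there is an $M$ such that, if $p>M$ and $G$ is a connected semisimple $F$-group of dimension $d>0$, then for every compact open subgroup $H$ of $G(F)$:
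\begin{enumerate}
\item $\zeta_H(s)$ is virtually rational, and so continues meromorphically to $\C$,
\item its abscissa of convergence is rational,
\item it is regular at the negative integers and vanishes at $s=-2$.
\end{enumerate}
\end{cor}

In the next two theorems, $\bG$ is an affine group scheme of finite type over the ring of integers $\cO$ of a number field.

\begin{thm}\label{thm:indep}
There is an $M$, depending only on $\bG$, with the following property. Let $F$ and $F'$ be local fields whose valuation rings $\fo$ and $\fo'$ are $\cO$-algebras, and whose residue fields are isomorphic over $\cO$ and of characteristic $p>M$. Then
\[
\C[\bG(\fo/\fp^\ell)]\cong\C[\bG(\fo'/\fp'^\ell)]\qquad\text{for all }\ell\geq1.
\]
\end{thm}

Thus, for $p$ large in terms of $n$, Onn's conjecture holds for $\GL_n$ at all levels, and $\SL_n(\F_p[[t]])$ has the same representation zeta function as $\SL_n(\Z_p)$. The theorem has content in characteristic zero too, as it puts no restriction on ramification. For unitary groups, see Remark~\ref{rem:unitary}.

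For congruence kernels we obtain a formula, valid over rings which need not be principal ideal rings. If $\omega$ is a character of the additive group of a Lie ring $\fn$, put $\rad\omega=\{X\in\fn\mid\omega([X,\fn])=1\}$.

\begin{thm}\label{thm:orbit}
There is an $M$, depending only on $\bG$, with the following property. Let $\Lambda$ be a finite commutative $\cO$-algebra whose order has no prime factor $\leq M$, and let $J$ be a nilpotent ideal of $\Lambda$. Let $N$ be the kernel of $\bG(\Lambda)\to\bG(\Lambda/J)$ and let $\fn=\Lie\bG\otimes_{\cO}J$. Then, for all $\delta\in\N$,
\[
r_\delta(N)=\delta^{-2}\,\#\{\omega\in\widehat\fn\mid |\fn:\rad\omega|=\delta^2\}.
\]
\end{thm}

\subsection{Outline of the proofs}
We do not construct or parametrise characters in characteristic $p$. By a formula of Frobenius, the character degrees of a finite group are determined by the distributions of the products of $g$ commutators, for $g=1,2,\dots$; we call $g$ the \emph{genus}. This formula was applied to representation growth by Aizenbud and Avni \cite{AA}, and the idea of combining it with a transfer principle is that of Hadas \cite{Hadas}. For each $g$, model theory describes the distribution for $p$ above a bound which depends on $g$. The difficulty is to treat all $g$ with the same $p$, and we do this in two steps.

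Sections~\ref{sec:model} and~\ref{sec:clifford} contain the necessary model theory and character theory. The first step is taken in Section~\ref{sec:lin}. There we replace the logarithm of a formal group by an \emph{algebraic} power series $\lambda$ which turns products of commutators into sums of Lie brackets, up to a change of variables. The point is that this property, for all $g$ together, follows from one equation in finitely many variables. We solve that equation by invariant theory and Artin approximation. Unlike the logarithm, an algebraic series has only finitely many primes in its denominators. This yields Theorem~\ref{thm:orbit}, and a formula for the central idempotent attached to the characters of a given degree of a congruence subgroup $N$.

The second step passes from $N$ to the groups containing it. In Section~\ref{sec:genus} we show that a product of commutators of random elements from prescribed cosets of $N$ is distributed like one in which all but boundedly many of the cosets are trivial. We prove this over unramified extensions of $\Q_p$, where the orbit method is available. The statement only needs to be checked in one genus, so it can be transferred to all fields with large $p$. In Section~\ref{sec:rat} we do this and deduce the theorems.

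\subsection{Remarks on small characteristic}
Our bounds $M$ are not explicit. Some bound is needed in Theorem~\ref{thm:indep}, whose conclusion fails for $\SL_2$ and $p=2$ by \cite{HS}. We do not know whether one is needed for the rationality in Theorem~\ref{thm:main}; in characteristic zero it is not, by \cite{SZ}. Our method uses that the group law is algebraic, so it does not cover all $\F_p[[t]]$-analytic groups. The two results quoted in Theorem~\ref{thm:cfsg} depend on the classification of finite simple groups; they are not used for Theorem~\ref{thm:orbit}.

\section{Tools from model theory}\label{sec:model}

We use the Denef--Pas language, as in \cite{CGH}. It has sorts for $F$, $k$ and $\Z$, with the ring language on the first two and the Presburger language on the third. It also has symbols for the valuation $\ord$ and the angular component $\ac$ defined by $\varpi$, and constants for the elements of $\Z[[t]]$, with $t$ read as $\varpi$. A set or function is \emph{definable} if it is given by one formula for all $F$. A \emph{motivic function} on a definable set $X$ is a finite sum of functions of the form
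\[
x\longmapsto\#Y_x\cdot q^{\alpha(x)}\prod_j\beta_j(x)\prod_j(1-q^{a_j})^{-1},
\]
where $Y\subseteq X\times k^r$ and $\alpha,\beta_j:X\to\Z$ are definable and the $a_j$ are non-zero integers. We extend such functions by zero outside $X$. The phrase \emph{for large $p$} means: for all $F$ whose residue characteristic exceeds a bound depending only on the formulas involved.

We need two results. The first is the quantifier elimination of Pas \cite{Pas}.

\begin{thm}\label{thm:pas}
For large $p$, a formula with free valued field variables $v$ is equivalent to a Boolean combination of formulas of the residue field sort and of the Presburger sort, in which $v$ occurs only through terms $\ac P(v)$ and $\ord P(v)$, for finitely many polynomials $P$ over $\Z[[t]]$.
\end{thm}

The second belongs to the integration theory of Cluckers and Loeser.

\begin{thm}[{\cite[Theorem~4.3.1]{CGH}}]\label{thm:int}
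Let $f$ be a motivic function on $X\times F^r$, and give $\fo^r$ measure $1$. There is a motivic function on $X$ which, for large $p$, equals $\int_{F^r}f(x,y)\,dy$ at every $x$ for which the integral converges absolutely.
\end{thm}

The next two lemmas are standard consequences of Theorem~\ref{thm:pas}. The first is a form of the Ax--Kochen--Ershov principle.

\begin{lem}\label{lem:transfer}
Let finitely many motivic functions $f(v,w,i)$ be given, where $v$ and $w$ are tuples of valued field variables and $i$ is a tuple of integer variables. Let $F$ and $F'$ have the same residue field, with $p$ large. Then for every $v$ over $F$ there is a $v'$ over $F'$ with the following property. For every $w'$ over $F'$ there is a $w$ over $F$ such that corresponding coordinates of $(v,w)$ and $(v',w')$ have the same valuation and angular component, and
\[
f_F(v,w,i)=f_{F'}(v',w',i)\qquad\text{for all $f$ and all $i$.}
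\]
\end{lem}
\begin{proof}
Apply Theorem~\ref{thm:pas} to the formulas occurring in the functions $f$. We get polynomials $P_j$, among which we include the coordinates, such that each $f(v,w,i)$ is determined by $k$, $i$ and the tuple $T(v,w)=(\ord P_j(v,w),\ac P_j(v,w))_j$. The condition $\exists w\;T(v,w)=\xi$ is a formula in $(v,\xi)$. So there are polynomials $Q_j$ such that the set $\{T(v,w)\}_w$ is determined by $k$ and $U(v)=(\ord Q_j(v),\ac Q_j(v))_j$.

Finally, the set of values of $U$ is defined by a formula with no free valued field variables. For large $p$, the valuation and angular component of a fixed element of $\Z[[t]]$ are its order and its leading coefficient, so this set depends only on $k$. Choose $v'$ with $U(v')=U(v)$, and then $w$ with $T(v,w)=T(v',w')$.
\end{proof}

\begin{lem}\label{lem:rational}
Let $f(v,i)$ be a motivic function on $F^r\times\Z^t$. For large $p$, every $v\in F^r$ and every affine map $L:\Z\to\Z^t$, the series $\sum_{i\geq0}f(v,L(i))T^i$ is rational over $\Q$, with a product of factors $1-q^aT^b$ as a denominator, where $a\in\Z$ and $b\in\N$.
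\end{lem}
\begin{proof}
Once $F$ and $v$ are fixed, Theorem~\ref{thm:pas} shows that the data in $f$ depend on $i$ through Presburger formulas. Hence there is a $b$ such that, for large $i$ in each class modulo $b$, the numbers $\#Y$ are constant and the functions $\alpha$ and $\beta_j$ are affine. On such a class, $f(v,L(i))$ is eventually a sum of polynomials in $i$ times geometric progressions whose ratios are powers of $q$.
\end{proof}

\section{Preliminaries on commutators and Clifford theory}\label{sec:clifford}

We write $\{x,y\}=xyx^{-1}y^{-1}$ for group commutators and $\{X,Y\}$ for commutator subgroups, keeping square brackets for Lie rings from now on. Put
\[
c_g(x_1,y_1,\dots,x_g,y_g)=\{x_1,y_1\}\cdots\{x_g,y_g\}.
\]

In this section $\Gamma$ is a finite group and $N$ is a normal subgroup. For $\theta\in\Irr(N)$, let $e_\theta=\theta(1)|N|^{-1}\sum_{w\in N}\theta(w)w^{-1}$ be its central idempotent in $\C[N]$. For $x,y\in\Gamma$ and $\bx=(x_1,y_1,\dots,x_g,y_g)\in\Gamma^{2g}$, define elements of $\C[\Gamma]$ by
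\[
\nu(x,y)=\frac1{|N|^2}\sum_{u\in xN,\ v\in yN}\{u,v\},\qquad \nu(\bx)=\nu(x_1,y_1)\cdots\nu(x_g,y_g).
\]
They depend only on the cosets modulo $N$, and they commute with $N$.

Suppose that $x$ fixes $\theta$. Conjugation by $x$ on the matrix algebra $e_\theta\C[N]$ is then conjugation by a unit $t_x$ of this algebra. The element $u_\theta(x)=t_x^{-1}x$ spans the centraliser of $N$ in $e_\theta\C[N]x$. It follows that $u_\theta(x)$ depends only on $xN$ up to a scalar, and that $u_\theta(x)u_\theta(y)\in\C^\times u_\theta(xy)$. These elements are invertible in the algebra they span, whose identity is $e_\theta$; this is the usual twisted group algebra of Clifford theory. Their commutators do not depend on the scalars chosen.

\begin{lem}\label{lem:nu}
For $\bx\in\Gamma^{2g}$, let $\Theta(\bx)$ be the set of $\theta\in\Irr(N)$ fixed by all the entries of $\bx$. Then
\[
\nu(\bx)=\sum_{\theta\in\Theta(\bx)}\theta(1)^{-2g}\prod_{i=1}^g\{u_\theta(x_i),u_\theta(y_i)\}.
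\]
\end{lem}
\begin{proof}
It suffices to compute $e_\theta\nu(x,y)$. Suppose first that $x$ and $y$ fix $\theta$. For $w,w'\in N$ we have
\[
e_\theta\{wx,w'y\}=\{wt_x,w't_y\}\{u_\theta(x),u_\theta(y)\}.
\]
By Schur's lemma, the average of the first factor over $w$ is $\theta(1)^{-1}\tr(w't_y)\,t_y^{-1}w'^{-1}$. By the Schur orthogonality relations, the average of $\tr(w't_y)\,e_\theta w'^{-1}$ over $w'$ is $\theta(1)^{-1}t_y$. So the first factor averages to $\theta(1)^{-2}e_\theta$, as required.

Now suppose that $e_\theta\nu(x,y)\neq0$; we show that $x$ and $y$ fix $\theta$. If $T\in\C[N]\gamma$ commutes with $N$, then $e_\theta T=Te_\theta=e_{{}^\gamma\theta}T$, so this element vanishes unless $\gamma$ fixes $\theta$. Taking $T=\nu(x,y)$ shows that $\{x,y\}$ fixes $\theta$. Averaging the identities
\[
\{wx,v\}=w(xvx^{-1})w^{-1}\cdot v^{-1},\qquad\{u,wy\}=u\cdot w(yu^{-1}y^{-1})w^{-1}
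\]
over $w\in N$ shows in the same way that $xyx^{-1}$ and $yx^{-1}y^{-1}$ fix $\theta$. Since $\{x,y\}=(xyx^{-1})y^{-1}=x(yx^{-1}y^{-1})$, so do $y$ and $x$.
\end{proof}

A special case is the formula of Frobenius,
\begin{equation}\label{eq:frob}
\nu(1,1)=\sum_{\theta\in\Irr(N)}\theta(1)^{-2}e_\theta.
\end{equation}
Note that this element is central in $\C[\Gamma]$.

\begin{defn}
A \emph{reduction to genus $h$} for $(\Gamma,N)$ is a map $\rho:(\Gamma/N)^{2h+2}\to(\Gamma/N)^{2h}$ such that $\nu(\bx)=\nu(\rho(\bx))\nu(1,1)$ for all $\bx$.
\end{defn}

By applying $\rho$ repeatedly to the first $2h+2$ entries, we obtain maps $\rho_g:(\Gamma/N)^{2g}\to(\Gamma/N)^{2h}$ for all $g\geq h$, with $\nu(\bx)=\nu(\rho_g(\bx))\nu(1,1)^{g-h}$.

Let $N\leq H\leq\Gamma$. Write $r_{j,\delta}(H)$ for the number of $\chi\in\Irr(H)$ which have degree $j\delta$ and lie above an irreducible character of $N$ of degree $\delta$. It is zero unless $j$ divides $|H:N|$ (see \cite[(11.29)]{Isaacs}). Put $E_\delta=\sum_{\theta(1)=\delta}e_\theta$, and for $T\in\C[\Gamma]$ let $\tau(T)$ be $|N|$ times the coefficient of $1$ in $T$.

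\begin{lem}\label{lem:moments}
If $\rho$ is a reduction to genus $h$, then for all $g\geq h$ and all $\delta$,
\[
\sum_{j}j^{2-2g}\,r_{j,\delta}(H)=|H:N|^{1-2g}\,\delta^{2h-2}\sum_{\bx\in(H/N)^{2g}}\tau\big(E_\delta\,\nu(\rho_g(\bx))\big).
\]
\end{lem}
\begin{proof}
By \eqref{eq:frob} for the group $H$, the average of $\nu(\bx)$ over $(H/N)^{2g}$ is $\sum_{\chi\in\Irr(H)}\chi(1)^{-2g}e_\chi$. Moreover, $E_\delta$ is the sum of the $e_\chi$ with $\chi$ above a character of degree $\delta$, and $\tau(e_\chi)=\chi(1)^2/|H:N|$. Hence
\[
\sum_j(j\delta)^{2-2g}\,r_{j,\delta}(H)=|H:N|^{1-2g}\sum_{\bx}\tau(E_\delta\,\nu(\bx)).
\]
It remains to use $E_\delta\,\nu(1,1)^{g-h}=\delta^{2h-2g}E_\delta$.
\end{proof}

\section{Linearisation of products of commutators}\label{sec:lin}

\subsection{Algebraic power series}
A tuple of power series is \emph{tangent to the identity} if it has no constant term and its linear part is the identity. It then has a compositional inverse over the same ring.

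Let $\K$ be a field of characteristic zero, and let $\K\langle x\rangle\subseteq\K[[x]]$ be the ring of series algebraic over $\K[x]$, where $x$ is a tuple of variables. Algebraic series are closed under substitution and compositional inversion. Since $\K\langle x\rangle$ is the henselisation of $\K[x]_{(x)}$, any finite tuple $f$ of its elements lies in an \'etale $\K[x]$-algebra. After an affine change of the generators of that algebra, we may write
\begin{equation}\label{eq:pres}
f(x)=P(x,y(x)),\qquad y(x)=Q(x,y(x)),\qquad y(0)=0,
\end{equation}
where $P$ and $Q$ are tuples of polynomials and $Q$ has no terms of degree less than two. We call $(P,Q)$ a \emph{presentation} of $f$. The coefficients of $f$ lie in any ring containing those of $P$ and $Q$.

We will use the nested approximation theorem. When $z$ and $Y$ are empty, it is Artin's approximation theorem.

\begin{thm}[{\cite{Pop1}; see \cite[Theorem~1]{Pop2}}]\label{thm:nested}
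Consider a finite system of polynomial equations over $\K\langle z,u\rangle$ in tuples of unknowns $Y$ and $Y'$. Any solution with $Y$ over $\K[[z]]$ and $Y'$ over $\K[[z,u]]$ is congruent modulo $(z,u)^2$ to a solution with $Y$ over $\K\langle z\rangle$ and $Y'$ over $\K\langle z,u\rangle$.
\end{thm}

\subsection{Linearisations and character degrees}
Let $x*y$ be a $d$-dimensional formal group law over a commutative ring $\Lambda$. The quadratic part of $\{x,y\}$ is a Lie bracket $[x,y]$ on $\Lambda^d$. For an alternating $d\times d$ matrix $S$, and for a tuple $u=(x_1,y_1,\dots,x_g,y_g)$ of column vectors, put
\[
\beta(S)=\sum_{i<j}S_{ij}[\mathbf e_i,\mathbf e_j],\qquad\sigma_g(u)=\sum_{i=1}^g(x_iy_i^{t}-y_ix_i^{t}),\qquad\mu_g(u)=\sum_{i=1}^g[x_i,y_i],
\]
where $(\mathbf e_i)$ is the standard basis. Then $\mu_g=\beta\circ\sigma_g$. For a $d\times d$ matrix $B$ write $B\cdot S=BSB^t$, so that $\sigma_g(Bu)=B\cdot\sigma_g(u)$. Below, the entries of $S$ above the diagonal are independent variables.

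\begin{defn}\label{def:lin}
A \emph{linearisation} of $*$ consists of a tuple $\lambda\in\Lambda[[z]]^d$ tangent to the identity, a matrix $B\in\M_d(\Lambda[[S,x,y]])$ with constant term $1$, and tuples $x',y'\in\Lambda[[S,x,y]]^d$, congruent to $x$ and $y$ respectively modulo $(S)+(x,y)^2$, such that
\begin{equation}\label{eq:lin}
\lambda\big(\lambda^{-1}(\beta(S))*\{x,y\}\big)=\beta(B\cdot S)+[x',y'].
\end{equation}
\end{defn}

\begin{lem}\label{lem:Phi}
Given a linearisation, there is for each $g$ a tuple $\Phi_g(u)$ over $\Lambda$, tangent to the identity, such that $\lambda\circ c_g=\mu_g\circ\Phi_g$.
\end{lem}
\begin{proof}
The case $g=0$ is trivial. Given $\Phi_g$, evaluate $B$, $x'$ and $y'$ at $S=\sigma_g(\Phi_g(u))$ and set $\Phi_{g+1}(u,x,y)=(B\Phi_g(u),x',y')$. This is tangent to the identity, since $S$ has order at least two in $u$. We have $\lambda^{-1}(\beta(S))=c_g(u)$, so \eqref{eq:lin} reads $\lambda\circ c_{g+1}=\mu_{g+1}\circ\Phi_{g+1}$.
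\end{proof}

\begin{prop}\label{prop:char}
Suppose that $*$ has a linearisation, and let $J$ be a finite nilpotent ideal of a commutative $\Lambda$-algebra. Let $N$ be the group $(J^d,*)$ and let $\fn$ be the Lie ring $J^d$. Then, for all real $\delta>0$ and all $z\in J^d$,
\[
\sum_{\substack{\theta\in\Irr(N)\\ \theta(1)=\delta}}\theta(1)\theta(z)=\sum_{\substack{\omega\in\widehat\fn\\ |\fn:\rad\omega|=\delta^2}}\omega(\lambda(z)).
\]
\end{prop}
\begin{proof}
Let $u$ be uniformly distributed in $J^{2gd}$. By \eqref{eq:frob}, the probability that $c_g(u)=z$ is
\[
|N|^{-1}\sum_\theta\theta(1)^{-2g}\,\theta(1)\overline{\theta(z)}.
\]
The average of $\omega([x,y])$ over $\fn^2$ is $|\fn:\rad\omega|^{-1}$. So, by Fourier inversion, the probability that $\mu_g(u)=\lambda(z)$ is
\[
|\fn|^{-1}\sum_\omega|\fn:\rad\omega|^{-g}\,\overline{\omega(\lambda(z))}.
\]
The two probabilities are equal by Lemma~\ref{lem:Phi}, because $\lambda$ and $\Phi_g$ induce permutations of $J^d$ and $J^{2gd}$. The sequences $(\delta^{-2g})_{g\geq1}$ for distinct $\delta>0$ are linearly independent, and the result follows.
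\end{proof}

\subsection{Existence of algebraic linearisations}
Now let $*$ be defined over $\K$. There is a tuple $\log$, tangent to the identity, which transforms $*$ into the Baker--Campbell--Hausdorff series of the bracket (see \cite[Part~II, Ch.~V]{Serre}). Let $\exp$ be its inverse. The next proof is a variant of the construction of symplectic expansions of surface groups \cite{Mass}; compare also the quadraticity theorem of Goldman and Millson \cite{GM}.

\begin{lem}\label{lem:log}
There is a linearisation over $\K$ with $\lambda=\log$.
\end{lem}
\begin{proof}
Consider the completed free Lie algebra over $\Q$ on $X$ and $Y$ of weight one and $Z$ of weight two. We claim that it has elements $W$, $X'$ and $Y'$, with $X'-X$ and $Y'-Y$ of weight at least two, such that
\[
\log\big(e^Z\{e^X,e^Y\}\big)=e^{\ad W}Z+[X',Y'].
\]
For $(W,X',Y')=(0,X,Y)$ the two sides agree in weights at most two. Suppose that they agree in weights less than $j$, where $j\geq3$. The difference in weight $j$ is a combination of brackets, so it can be written as $[W_1,Z]+[X_1,Y]+[X,Y_1]$, with $W_1$ of weight $j-2$ and $X_1,Y_1$ of weight $j-1$. Adding $(W_1,X_1,Y_1)$ to $(W,X',Y')$ changes the right-hand side by this element and by terms of higher weight. The claim follows in the limit. Now substitute $Z=\beta(S)$, $X=\log x$ and $Y=\log y$, and put $B=e^{\ad W}$. As $B$ is a Lie automorphism, $B\beta(S)=\beta(B\cdot S)$.
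\end{proof}

The following lemma lets us pass from the single genus $g=d$ to an identity in $S$.

\begin{lem}\label{lem:equiv}
Let $\phi$ and $\Psi$ be tuples over $\K$, tangent to the identity, such that $\phi\circ\mu_d=\mu_d\circ\Psi$. Then there is a $C\in\M_d(\K[[S]])$ with constant term $1$ such that $\phi(\beta(S))=\beta(C(S)\cdot S)$.
\end{lem}
\begin{proof}
Write $\mu=\mu_d$ and $\sigma=\sigma_d$, and regard $u$ as a $d\times2d$ matrix with rows $u_1,\dots,u_d$. Then $\sigma(u)_{ij}=\langle u_i,u_j\rangle$ for the standard symplectic form on $\K^{2d}$. So $\sigma$ and $\mu$ are invariant under $\Sp_{2d}$ acting on the rows.

The substitution operators satisfy $\Psi^*\mu^*=\mu^*\phi^*$. Since $\Psi^*-1$ and $\phi^*-1$ raise the order of a series, $\eta=\log\Psi^*$ and $\xi=\log\phi^*$ are well defined derivations, and $\eta\mu^*=\mu^*\xi$. As vector fields they vanish to order at least two, and the last equation says that
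\[
d\mu_u(\eta(u))=\xi(\mu(u)).
\]
The left-hand side is linear and $\Sp_{2d}$-equivariant in $\eta$, and the right-hand side is invariant. The vector fields of each degree form a finite dimensional rational $\Sp_{2d}$-module. Projecting onto the invariants in each degree, we obtain an invariant vector field $\bar\eta$, of order at least two, with $\bar\eta\mu^*=\mu^*\xi$. Then $\exp(\bar\eta)\mu^*=\mu^*\phi^*$. Replacing $\Psi^*$ by $\exp\bar\eta$, we may thus assume that $\Psi$ is $\Sp_{2d}$-equivariant.

Let $\Psi_i$ be the $i$-th row of $\Psi$ and let $v\in\K^{2d}$ be a further vector variable. The homogeneous parts of $\langle\Psi_i(u),v\rangle$ are invariants which are linear in $v$. By the first fundamental theorem for $\Sp_{2d}$ \cite[Ch.~VI]{Weyl}, invariants of vectors are polynomials in their symplectic products. Hence $\Psi(u)=C(\sigma(u))u$ for some $C\in\M_d(\K[[S]])$, and the linear terms show that $C(0)=1$. The required identity therefore holds after substituting $S=\sigma(u)$. This substitution is injective on $\K[[S]]$, because $\sigma$ is homogeneous and maps onto the alternating matrices: take $x_i=\mathbf e_i$ and $y_i=\sum_{j>i}S_{ij}\mathbf e_j$.
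\end{proof}

\begin{thm}\label{thm:alg}
A formal group law over $\K$ given by algebraic power series has a linearisation consisting of algebraic power series.
\end{thm}
\begin{proof}
We first find $\lambda$. By Lemmas~\ref{lem:log} and~\ref{lem:Phi}, $\log\circ\,c_d=\mu_d\circ\widehat\Phi$ for some $\widehat\Phi$ tangent to the identity. Using the usual device for left-right equivalence of map germs, consider the system
\[
\lambda(z)-\mu_d(\Phi(z,u))=R(z,u)\,(z-c_d(u))
\]
in the unknowns $\lambda$, $\Phi$ and a $d\times d$ matrix $R$. Its coefficients are algebraic. It has a formal solution with $\lambda=\log$ and $\Phi=\widehat\Phi(u)$, since the entries of $\log z-\log c_d(u)$ lie in the ideal generated by those of $z-c_d(u)$. Take an algebraic solution as in Theorem~\ref{thm:nested} and substitute $z=c_d(u)$. We obtain $\lambda\circ c_d=\mu_d\circ\Phi$, where $\lambda$ and $\Phi$ are tangent to the identity and $\lambda$ is algebraic.

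Put $\phi=\lambda\circ\exp$ and $\Psi=\Phi\circ\widehat\Phi^{-1}$. Then $\phi\circ\mu_d=\mu_d\circ\Psi$ and $\phi^{-1}\circ\mu_d=\mu_d\circ\Psi^{-1}$. Let $C$ and $C^-$ be the matrices which Lemma~\ref{lem:equiv} provides for $\phi$ and $\phi^{-1}$. Put $S_1=C^-(S)\cdot S$, so that $\lambda^{-1}(\beta(S))=\exp\beta(S_1)$. Let $B_1$, $x_1$ and $y_1$ be the series of Lemma~\ref{lem:log} evaluated at $(S_1,x,y)$, and put $S_2=B_1\cdot S_1+\sigma_1(x_1,y_1)$. Then
\begin{align*}
\lambda\big(\lambda^{-1}(\beta(S))*\{x,y\}\big)&=\phi(\beta(S_2))=\beta(C(S_2)\cdot S_2)\\
&=\beta\big((C(S_2)B_1C^-(S))\cdot S\big)+[C(S_2)x_1,C(S_2)y_1].
\end{align*}
Thus, for our $\lambda$, equation \eqref{eq:lin} has a formal solution $(B,x',y')$ satisfying the congruences of Definition~\ref{def:lin}. With $\lambda$ fixed, \eqref{eq:lin} is a polynomial system in $(B,x',y')$ over $\K\langle S,x,y\rangle$. By Theorem~\ref{thm:nested} it has an algebraic solution satisfying the same congruences.
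\end{proof}

\section{Reduction of the genus over unramified fields}\label{sec:genus}

For an algebraic $F$-group $G\leq\GL_n$ and $m\geq1$, we write
\[
\Gamma=G(F)\cap\GL_n(\fo),\qquad N_m=\Gamma\cap(1+\M_n(\fp^m)).
\]
This section proves the following statement, which resembles the stabilisation of homomorphisms from surface groups to finite groups in \cite{DT}. What matters for us is that $h$ does not depend on $q$, $m$ or $\ell$.

\begin{prop}\label{prop:genus}
For every $n$ there is an $h=h(n)$ with the following property. If $F$ is unramified over $\Q_p$, $p\geq n^2+3$, and $G\leq\GL_n$ is an algebraic $F$-group, then $(\Gamma/N_\ell,N_m/N_\ell)$ has a reduction to genus $h$ whenever $1\leq m\leq\ell$.
\end{prop}

We keep these hypotheses throughout the section. Put $d=\dim G$, $\fg=\Lie G\cap\M_n(\fo)$, $N=N_m$ and $\fn=p^m\fg$. We need two results on finite groups.

\begin{thm}\label{thm:cfsg}\leavevmode
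\begin{enumerate}
\item \textup{(Kov\'acs and Robinson \cite{KR})} The quotient of a subgroup of $\GL_n(k)$ by its largest normal $p$-subgroup can be generated by $\lfloor3n/2\rfloor$ elements.
\item \textup{(Nikolov and Segal \cite{NS})} There is a function $w(r)$ such that, in a finite group with $r$ generators, each element of the derived subgroup is a product of $w(r)$ commutators.
\end{enumerate}
\end{thm}

\subsection{Stabilisers of characters}
Call $X\in\M_n(\fo)$ \emph{topologically nilpotent}, and $1+X$ \emph{topologically unipotent}, if $X$ is nilpotent modulo $p$. Then $X^j$ is divisible by $p^{\lfloor j/n\rfloor}$. As $p>2n$, the matrix series $\exp$ and $\log$ are inverse bijections between these two sets of matrices, and modulo $p$ they are given by their terms of degree less than $n$.

For such $X$ we have $e^X\in\Gamma$ if and only if $X\in\fg$. Indeed, if $X\in\fg$, the equations of $G$ vanish on $e^{tX}$ for small $t$, hence for all $t\in\fo$ by the identity theorem for power series. Conversely, if $e^X\in\Gamma$, then $p^jX\in\Lie G$ for large $j$. In particular $N=\exp\fn$, which is a uniform pro-$p$ group. Lie subalgebras and ideals will always be $\fo$-submodules. The next lemma is a form of Lazard's correspondence.

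\begin{lem}\label{lem:lazard}
Let $\fr\subseteq\fg$ be a Lie subalgebra consisting of topologically nilpotent matrices, and let $\fa$ be an ideal of $\fr$. Then $\exp\fr$ is a pro-$p$ subgroup of $\Gamma$ with normal subgroup $\exp\fa$. For $Y\in\fr$ and $Z\in\fa$ we have $e^Y\exp\fa=\exp(Y+\fa)$ and
\[
\log(e^Ye^Z)\equiv Y+Z \bmod[\fr,\fa],\qquad\log\{e^Y,e^Z\}\equiv[Y,Z]\bmod[\fr,[\fr,\fa]].
\]
\end{lem}
\begin{proof}
By Engel's theorem, a product of $n$ elements of $\fr$ is divisible by $p$, so the formal identities between $\exp$, $\log$ and the Baker--Campbell--Hausdorff series hold on $\fr$. For $Y\in\fr$ the powers of $\ad Y$ tend to zero. So Engel's theorem, applied to $\mathfrak b/p\mathfrak b$, also gives $(\ad\fr)^{n^2}\mathfrak b\subseteq p\mathfrak b$ for every ideal $\mathfrak b$ of $\fr$.

The part of degree $j$ of the Baker--Campbell--Hausdorff series is $p^{-\lfloor(j-1)/(p-1)\rfloor}$ times a $\Z_p$-linear combination of Lie monomials \cite[Ch.~II, \S8]{Bour}, and this bound is preserved by composition. Consider $\log(e^Ye^Z)$, $\log\{e^Y,e^Z\}$ and $\log(e^{-Y}e^{Y+Z})$. Their non-zero Lie monomials of degree $j\geq2$ involve $Z$ and lie in $(\ad\fr)^{j-1}\fa$. For $j\geq3$, the part of degree $j$ therefore lies in
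\[
p^{\lfloor(j-3)/n^2\rfloor-\lfloor(j-1)/(p-1)\rfloor}\,[\fr,[\fr,\fa]].
\]
Since $p\geq n^2+3$, the exponent is non-negative and tends to infinity. This gives the congruences and the assertions on subgroups and cosets. Finally, $\exp\fr$ is pro-$p$ because its reduction modulo $p$ consists of unipotent matrices.
\end{proof}

\begin{lem}\label{lem:stab}
For each $\theta\in\Irr(N)$ there is a Lie subalgebra $\fk_\theta\subseteq\fg$ such that, for topologically nilpotent $X\in\fg$, the element $e^X$ fixes $\theta$ if and only if $X\in\fk_\theta$.
\end{lem}
\begin{proof}
By the orbit method for uniform groups with $p\geq5$ (see \cite{JZ,GS}), the formula $\theta(e^Y)=|\Omega|^{-1/2}\sum_{\omega\in\Omega}\omega(Y)$ defines a bijection between the $N$-orbits $\Omega\subseteq\widehat\fn$ and $\Irr(N)$. Choose $\omega$ in the orbit of $\theta$, and put
\[
\fs=\{Y\in\fg\mid\omega([Y,\fn])=1\},\qquad\fk_\theta=\fs+\fn.
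\]
These are Lie subalgebras, by the Jacobi identity and because $\fn$ is an ideal and an $\fo$-module.

Now $e^X$ fixes $\theta$ if and only if some element of $e^XN$ fixes $\omega$. By Lemma~\ref{lem:lazard} with $\fr=\fo X+\fn$, we have $e^XN=\exp(X+\fn)$. An element $e^Y$ of this coset fixes $\omega$ if and only if $\omega$ is trivial on $(e^{\ad Y}-1)\fn=[Y,U\fn]$, where
\[
U=1+(\ad Y)\sum_{j\geq1}\frac{(\ad Y)^{j-1}}{(j+1)!}.
\]
The sum is an endomorphism of $\fn$, since $\lfloor(j-1)/n^2\rfloor\geq\lfloor j/(p-1)\rfloor$. Hence $U-1$ is nilpotent on $\fn/p\fn$, and $U\fn=\fn$. So $e^Y$ fixes $\omega$ if and only if $Y\in\fs$.
\end{proof}

Fix $\bx\in\Gamma^{2g}$, for some $g$. Let $\Theta=\Theta(\bx)\subseteq\Irr(N/N_\ell)$ be as in Lemma~\ref{lem:nu}, and let $K$ be the group of elements of $\Gamma$ fixing every $\theta\in\Theta$. It contains $N$ and the entries of $\bx$. Let $R$ be the largest normal pro-$p$ subgroup of $K$. Since $R\geq K\cap N_1\geq N$, Theorem~\ref{thm:cfsg}\,\emph{i)} gives $k_1,\dots,k_r\in K$ generating $K$ modulo $R$, with $r=\lfloor3n/2\rfloor$.

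\begin{lem}\label{lem:gens}
The set $\fr=\log R$ is a Lie subalgebra of $\fg$. If $b_1,\dots,b_d$ are the exponentials of an $\fo$-basis of $\fr$, then $\Theta$ is the set of characters in $\Irr(N/N_\ell)$ fixed by $k_1,\dots,k_r,b_1,\dots,b_d$.
\end{lem}
\begin{proof}
Let $\fr'$ be the Lie subalgebra generated by $\log R$. The reduction of $R$ is unitriangular in some basis of $k^n$, so the reduction of $\fr'$ is strictly triangular. By Lemma~\ref{lem:lazard}, $\exp\fr'$ is a pro-$p$ group. It contains $R$ and is normalised by $K$. It lies in $K$, because $\fr'\subseteq\fk_\theta$ for all $\theta\in\Theta$. Hence it equals $R$, and $\fr=\fr'$.

If $\theta$ is fixed by the $b_i$, then $\fr\subseteq\fk_\theta$, so $\theta$ is fixed by $R$. If it is also fixed by the $k_i$, then it is fixed by $K$, hence by the entries of $\bx$. The converse is clear.
\end{proof}

\subsection{Commutators in a central extension}
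By \cite[(11.15)]{Isaacs} and its proof, we may scale the elements $u_\theta(x)$, for $\theta\in\Theta$ and $x\in K/N$, so that their factor sets take values in a finite group $W$ of roots of unity. Then
\[
\widetilde K=\big\{\big(x,(\zeta_\theta u_\theta(x))_{\theta\in\Theta}\big)\bigm| x\in K/N,\ \zeta_\theta\in W\big\}
\]
is a finite central extension of $K/N$. For $x,y\in K$, let $x\wedge y\in\widetilde K$ be the commutator of any lifts of $xN$ and $yN$. Its $\theta$-component is $\{u_\theta(x),u_\theta(y)\}$. We have
\begin{equation}\label{eq:wedge}
xy\wedge z={}^x(y\wedge z)\,(x\wedge z),\qquad x\wedge yz=(x\wedge y)\,{}^y(x\wedge z).
\end{equation}

The number of generators of $R/N$ can grow with $q$, so Theorem~\ref{thm:cfsg}\,\emph{ii)} cannot simply be applied to $\widetilde K$. The following relation compensates for this. For $x\in R$ and $\alpha\in\fo$, put $x^\alpha=\exp(\alpha\log x)\in R$.

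\begin{lem}\label{lem:twist}
We have $x\wedge x^\alpha=1$ for all $x\in R$ and $\alpha\in\fo$.
\end{lem}
\begin{proof}
Let $u\in xN$. By Lemma~\ref{lem:lazard}, $u^\alpha\in x^\alpha N$, so $v\mapsto vu^\alpha$ is a bijection from $N/N_\ell$ to $x^\alpha N/N_\ell$. As $u^\alpha$ commutes with $u$, we have $\{u,vu^\alpha\}=\{u,v\}$. Therefore $\nu(x,x^\alpha)=\nu(x,1)$, and Lemma~\ref{lem:nu} gives $\{u_\theta(x),u_\theta(x^\alpha)\}=e_\theta$ for all $\theta\in\Theta$.
\end{proof}

\begin{lem}\label{lem:width}
Every element of $\{\widetilde K,\widetilde K\}$ is a product of $w(r)+r+d$ commutators.
\end{lem}
\begin{proof}
Put $\fr_1=\fr$, $\fr_{j+1}=[\fr,\fr_j]+\fn$ and $R_j=\exp\fr_j$. Then $R_j=N$ for large $j$. By Lemma~\ref{lem:lazard}, $\log$ induces group isomorphisms $R_j/R_{j+1}\cong\fr_j/\fr_{j+1}$, and $R_{j+1}=\{R,R_j\}R_{j+2}$. Hence $R_2=\{R,R\}N$, and every element of $R$ has the form $\prod_ib_i^{\alpha_i}$ modulo $\{R,R\}N$, with $\alpha_i\in\fo$.

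Let $\widetilde R_j$ be the preimage of $R_j/N$ in $\widetilde K$, and put $\widetilde R=\widetilde R_1$ and $C_j=\{\widetilde R,\widetilde R_j\}$. Then $C_j=1$ for large $j$. Since $C_j\leq\widetilde R_{j+1}$, the group $C_j/C_{j+1}$ is central in $\widetilde R/C_{j+1}$. By \eqref{eq:wedge}, $\wedge$ induces a bimultiplicative map $R\times R_j\to C_j/C_{j+1}$. Its values generate the target, and it is trivial on $R\times R_{j+1}$ and on $\{R,R\}N\times R_j$.

Let $y\in R$, $z\in R_j$ and $\alpha\in\fo$. Both $(yz)^\alpha$ and $y^\alpha z^\alpha$ have logarithm $\alpha\log y+\alpha\log z$ modulo $\fr_{j+1}$. So $(yz)^\alpha=y^\alpha z'$ with $z'\in z^\alpha R_{j+1}$. By Lemma~\ref{lem:twist} and \eqref{eq:wedge}, we have modulo $C_{j+1}$
\[
1=yz\wedge y^\alpha z'\equiv(z\wedge y^\alpha)(z\wedge z^\alpha)(y\wedge y^\alpha)(y\wedge z^\alpha)=(z\wedge y^\alpha)(y\wedge z^\alpha).
\]
Thus $y^\alpha\wedge z\equiv y\wedge z^\alpha$. It follows that every element of $C_j/C_{j+1}$ has the form $\prod_{i=1}^d(b_i\wedge z_i)$ with $z_i\in R_j$, since these products form a subgroup containing the generators.

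We now use the successive approximation familiar from the work of Stroud and Serre on nilpotent groups. For $y_i\in R$ and $z_i\in R_j$,
\[
\prod_i(b_i\wedge y_iz_i)\equiv\prod_i(b_i\wedge y_i)\prod_i(b_i\wedge z_i)\mod C_{j+1}.
\]
By induction on $j$, every element of $C_1$ equals $\prod_{i=1}^d(b_i\wedge y_i)$ for some $y_i\in R$.

Let $L\leq\widetilde K$ be generated by one lift of each $k_i$, so that $\widetilde K=L\widetilde R$. The abelian group $V=\widetilde R/C_1$ is an $L$-module, and $\{\widetilde K,\widetilde R\}/C_1=\sum_i(k_i-1)V$. So each element of $\{\widetilde K,\widetilde R\}$ is a product of $r+d$ commutators. Finally, $\{\widetilde K,\widetilde K\}=\{L,L\}\{\widetilde K,\widetilde R\}$, and Theorem~\ref{thm:cfsg}\,\emph{ii)} applies to $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:genus}]
Let $h=w(r)+2r+2n^2$ and let $\bx=(x_1,y_1,\dots)\in\Gamma^{2h+2}$. By Lemma~\ref{lem:width}, there are $w(r)+r+d$ pairs $(x_i',y_i')$ in $K^2$ with $\prod_i(x_i\wedge y_i)=\prod_i(x_i'\wedge y_i')$. Let $\by\in\Gamma^{2h}$ consist of these pairs, the pairs $(k_i,1)$ and $(b_i,1)$, and as many pairs $(1,1)$ as are needed. Then $\Theta(\by)=\Theta(\bx)$ by Lemma~\ref{lem:gens}, and Lemma~\ref{lem:nu} gives $\nu(\bx)=\nu(\by)\nu(1,1)$.
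\end{proof}

\section{Rationality of the zeta functions}\label{sec:rat}

From now on the characteristic of $F$ is arbitrary.

\subsection{Families of algebraic groups}
Let $\bG\leq\GL_n$ be a smooth closed subgroup scheme of relative dimension $d$ over a ring $A$. Let $z=z(x)$ be a $d$-tuple of entries of the matrix $x-1$, such that the corresponding projection $\Lie\bG\to A^d$ is an isomorphism. Then $z$ is a system of formal coordinates along the identity section. So we obtain a matrix $x(z)$ of power series inverse to $z$, and a formal group law $*$ over $A$ with $x(z*z')=x(z)x(z')$. If $A$ is a field, these series are algebraic, because $z$ is \'etale at the identity.

\begin{defn}
A \emph{family} consists of a finitely generated domain $A$ of characteristic zero, $\bG$ and $z$ as above, and a linearisation of $*$ over $A$, together with presentations over $A$ of $x(z)$, of $*$ and of the series in the linearisation. A \emph{point} is a homomorphism $a:A\to F$; it gives an $F$-group $\bG_a$. The point is \emph{adapted} if the basis of $\Lie\bG_a$ dual to $z$ lies in $\M_n(\fo)$, and \emph{integral} if $a(A)\subseteq\fo$.
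\end{defn}

Integral points are clearly adapted.

\begin{lem}\label{lem:families}\leavevmode
\begin{enumerate}
\item Let $A_0$ be a finitely generated domain of characteristic zero with fraction field $\K$. Every algebraic $\K$-subgroup of $\GL_n$ extends to a group scheme $\bG$ over some $A=A_0[1/f]$, $f\neq0$, such that $(A,\bG)$ underlies finitely many families and every point is adapted for one of them.
\item Given $n$ and $D$, there are finitely many families such that, for large $p$, every $G\leq\GL_n$ defined in degree $D$ over $F$ equals $\bG_a$ for an adapted point $a$ of one of them.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{i)} The group is smooth over $\K$, so it extends to a smooth subgroup scheme over some $A_0[1/f]$, whose Lie algebra is a free direct summand of $\M_n$. Each non-zero Pl\"ucker coordinate of the Lie algebra gives a choice of $z$ over $\K$, and for each choice Theorem~\ref{thm:alg} gives an algebraic linearisation. Enlarge $f$ so that these Pl\"ucker coordinates are units and all the presentations are defined over $A$. The required identities hold over $A$, since $A\subseteq\K$. Given $a$, choose a Pl\"ucker coordinate whose image in $F$ has the largest absolute value. By Cramer's rule, $a$ is adapted for the corresponding $z$.

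\emph{ii)} At most $\binom{n^2+D}{D}$ equations are needed. Their coefficients form an affine space over $\Z$, and the points at which the equations define a subgroup over an algebraically closed field form a constructible subset $\mathcal C$. We argue by Noetherian induction on this space. It suffices to deal with the $F$-points lying in $\mathcal C$ and in some non-empty open part of a given integral closed subscheme $\operatorname{Spec}A_0$. If $A_0$ has positive characteristic, we exclude that prime. If the generic point is not in $\mathcal C$, then an open part misses $\mathcal C$. Otherwise, the reduced zero set over the generic point is an algebraic group and we apply \emph{i)}. After enlarging $f$, the scheme $\bG$ is the reduced zero set over $A$. Then $G$ and $\bG_a$ are smooth and have the same geometric points, so they are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbit}]
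Embed the generic fibre of $\bG$ in some $\GL_n$. By Lemma~\ref{lem:families}\,\emph{i)}, for large $M$ the base change of $\bG$ to $\cO[1/M!]$ underlies a family. Then $z$ identifies $N$ with $(J^d,*)$. Evaluate the formula of Proposition~\ref{prop:char} at the identity.
\end{proof}

\subsection{Sums of characters as motivic functions}
Fix a family. By choosing generators of $A$, we regard its points as forming a definable set. Let $\Gamma$ and $N_m$ be the groups attached to $\bG_a$ at the start of Section~\ref{sec:genus}.

Call $(a,m)$ \emph{admissible} if $m\geq1$ and $z:N_m\to(\fp^m)^d$ is a bijective isometry for the maximum norms. This is a definable condition. When it holds, $z$ maps cosets of $N_\ell$ to cosets of $(\fp^\ell)^d$ for all $\ell\geq m$, so it takes the Haar probability measure of $N_m$ to $q^{md}\,dz$. By Theorem~\ref{thm:int}, on the admissible pairs, averages of motivic functions over $N_m$ are motivic.

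In the next proof, the description of radicals by minors is the one used in characteristic zero in \cite{JZ,AKOV1}.

\begin{prop}\label{prop:eps}
There is a motivic function $\varepsilon(a,m,\ell,i,x)$ with the following property. For large $p$ and every adapted point $a$ there is an $m_0$, equal to $1$ if $a$ is integral, such that for all $m\geq m_0$:
\begin{enumerate}
\item $(a,m)$ is admissible and the character degrees of $N_m$ are powers of $q$;
\item for $\ell\geq m$ and $i\geq0$, the function $\varepsilon$ vanishes for $x\notin N_m$, and otherwise
\[
\varepsilon(a,m,\ell,i,x)=\sum_{\theta\in\Irr(N_m/N_\ell),\ \theta(1)=q^i}\theta(1)\theta(x);
\]
\item if $\Lie\bG_a$ is perfect, there is an $\ell_0\geq m$ such that, for all $i$, every $\theta\in\Irr(N_m)$ of degree $q^i$ is trivial on $N_{2i+\ell_0}$; if it is not perfect, $N_m$ has infinitely many characters of degree one.
\end{enumerate}
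\end{prop}
\begin{proof}
Specialise all the series at $a$. For $b\geq0$ and $t=\varpi^b$, rescale $x(z)-1$, $*$, $\lambda$ and the polynomials $Q$ of the presentations by $f\mapsto t^{-1}f(t\,\cdot)$. Replace $B$ by $B(t^2S,tx,ty)$, replace $x'$ by $t^{-1}x'(t^2S,tx,ty)$, and likewise for $y'$. The bracket is multiplied by $t$, and we obtain a linearisation of the rescaled group law. By \eqref{eq:pres} all our series converge near the origin, and the linear part of $x(z)$ is integral because $a$ is adapted. Hence, for large $b$, all the rescaled data have coefficients in $\fo$. If $a$ is integral we take $b=0$.

Let $m>b$. Then $x(z)$ maps $(\fp^m)^d$ into $N_m$ without increasing distances. Its left inverse $z$ does not increase distances either, so it is an isometry. It is onto as soon as $z$ is injective on $N_m$. This holds for large $m$ by the inverse function theorem, and for all $m\geq1$ if $a$ is integral, since $z$ is then a system of formal coordinates over $\fo$. This defines $m_0>b$. For $\ell\geq m\geq m_0$ we apply Proposition~\ref{prop:char} to the rescaled law and $J=\fp^{m-b}/\fp^{\ell-b}$. After scaling back, it describes the characters of $N_m/N_\ell$ in terms of $\lambda$ and the Lie ring $\fn=(\fp^m/\fp^\ell)^d$ with the original bracket.

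Fix a character $\psi$ of $F$ which is trivial on $\fo$ but not on $\fp^{-1}$. The characters of $\fn$ are $\omega_v(X)=\psi(v\cdot X)$, for $v\in(\fp^{-\ell}/\fp^{-m})^d$. Consider the alternating matrix
\[
\mathcal M(v)=\varpi^{2m}\big(v\cdot[\mathbf e_j,\mathbf e_{j'}]\big)_{j,j'}.
\]
For $X\in\fo^d$, the class of $\varpi^mX$ lies in $\rad\omega_v$ if and only if $\mathcal M(v)X\in\fo^d$. By the theory of elementary divisors, $|\fn:\rad\omega_v|$ is therefore the largest absolute value of a minor of $\mathcal M(v)$, including the empty minor $1$. It is an even power of $q$, since the elementary divisors of an alternating matrix come in pairs. This proves \emph{i)}. It also shows that
\[
V_i=\{v\in(\fp^{-\ell})^d\mid|\fn:\rad\omega_v|=q^{2i}\}
\]
is given by one formula in $(a,m,\ell,i,v)$ and is stable under $\fo^\times$.

The average of $\psi(\alpha y)$ over $\alpha\in\fo^\times$ is the motivic function $\kappa(y)$ which equals $1$ if $\ord y\geq0$, equals $(1-q)^{-1}$ if $\ord y=-1$, and vanishes otherwise. So the sum in \emph{ii)} equals
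\[
q^{-md}\int_{V_i}\psi\big(v\cdot\lambda(z(x))\big)\,dv=q^{-md}\int_{V_i}\kappa\big(v\cdot\lambda(z(x))\big)\,dv.
\]
Let $(P,Q)$ be the presentation of $\lambda$. For $z\in(\fp^m)^d$ and $m>b$, the map $y\mapsto Q(z,y)$ is a contraction on the tuples with entries in $\fp^m$, and $\lambda(z)=P(z,y)$ for its fixed point $y$. Thus $\lambda(z)$ agrees with the definable function of $(a,m,z)$ which equals $P(z,y)$ if $y=Q(z,y)$ has a unique solution over $\fp^m$, and is zero otherwise. Now \emph{ii)} follows from Theorem~\ref{thm:int}.

Taking $x=1$ gives
\[
r_{q^i}(N_m/N_\ell)=q^{-2i-md}\operatorname{vol}(V_i).
\]
Write $\ord v$ for the least valuation of a coordinate of $v$. If the brackets span $F^d$, there is a $c\geq0$ such that $\mathcal M(v)$ always has an entry of valuation at most $2m+\ord v+c$. For $v\in V_i$ this forces $\ord v\geq-(2i+\ell_0)$, where $\ell_0=2m+c$. So $r_{q^i}(N_m/N_\ell)$ is constant for $\ell\geq2i+\ell_0$. If the brackets do not span $F^d$, then $\mathcal M(v)=0$ on a line, and the number of classes of $V_0$ modulo $(\fp^{-m})^d$ tends to infinity with $\ell$. This proves \emph{iii)}.
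\end{proof}

\subsection{Transfer of the reduction of the genus}
Let $h=h(n)$ be as in Proposition~\ref{prop:genus}. For admissible $(a,m)$ and $\ell\geq m$, we use the notation of Section~\ref{sec:clifford} for the pair $(\Gamma/N_\ell,N_m/N_\ell)$, and introduce two functions.

For $\bx\in\Gamma^{2h+2}$ and $\by\in\Gamma^{2h}$, let $\Delta(a,m,\ell,\bx,\by)$ be the sum of the squares of the coefficients of $\nu(\bx)-\nu(\by,1,1)$. The coefficients are real, so $\Delta=0$ if and only if $\nu(\bx)=\nu(\by)\nu(1,1)$. The standard inner product of $\nu(\bx)$ and $\nu(\bx')$ is the measure of the set of $(\bw,\bw')\in N_m^{2h+2}\times N_m^{2h+2}$ with
\[
c_{h+1}(\bx\bw)\equiv c_{h+1}(\bx'\bw')\mod\fp^\ell,
\]
where tuples are multiplied entrywise. Hence $\Delta$ is motivic.

Let $I(a,m,\ell,i,\by)$ be the average of $\varepsilon(a,m,\ell,i,c_h(\by\bw))$ over $\bw\in N_m^{2h}$. This too is motivic. When $a$ is adapted and $m\geq m_0$, Proposition~\ref{prop:eps} gives
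\begin{equation}\label{eq:I}
I(a,m,\ell,i,\by)=\tau\big(E_{q^i}\,\nu(\by)\big).
\end{equation}

\begin{prop}\label{prop:allF}
For large $p$ and every admissible $(a,m)$ over $F$, there is a map $\rho:(\Gamma/N_m)^{2h+2}\to(\Gamma/N_m)^{2h}$ which is a reduction to genus $h$ for $(\Gamma/N_\ell,N_m/N_\ell)$, for all $\ell\geq m$ simultaneously.
\end{prop}
\begin{proof}
Let $F'$ be the unramified extension of $\Q_p$ with residue field $k$. We apply Lemma~\ref{lem:transfer} with $v=(a,\bx)$ and $w=\by$. The functions are $\Delta$ and the characteristic functions of the three conditions that $(a,m)$ be admissible, that $\bx\in\Gamma^{2h+2}$, and that $\by\in\Gamma^{2h}$.

Given $(a,\bx)$ over $F$, we get $(a',\bx')$ over $F'$. Given also $\ell$, Proposition~\ref{prop:genus} provides $\by'$ with $\Delta(a',m,\ell,\bx',\by')=0$. Hence there is a $\by\in\Gamma^{2h}$ with $\Delta(a,m,\ell,\bx,\by)=0$. The identity $\nu(\bx)=\nu(\by)\nu(1,1)$ for one $\ell$ implies it for all smaller $\ell\geq m$, by projection. Since $(\Gamma/N_m)^{2h}$ is finite, some $\by$ works for all $\ell$.
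\end{proof}

\subsection{Finishing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The compact group $H$ stabilises a lattice in $F^n$, and conjugation in $\GL_n(F)$ preserves the degrees of equations. So we may assume that $H\leq\GL_n(\fo)$. Choose $M$ so that Lemma~\ref{lem:families}\,\emph{ii)} holds for $p>M$, and so that the results above and Lemma~\ref{lem:rational} for $I$ hold for each of its finitely many families. Then $G=\bG_a$ for an adapted point $a$. Fix $m\geq m_0$ with $N=N_m\leq H$.

If $\Lie G$ is not perfect, then $H$ is not FAb, by Proposition~\ref{prop:eps}\,\emph{iii)}. Suppose that it is perfect. Then $N$ is representation rigid by the same proposition, and hence so is $H$. This applies equally to every open subgroup of $H$, so $H$ is FAb.

For each divisor $j$ of $|H:N|$, put $Z_j(T)=\sum_{i\geq0}r_{j,q^i}(H)T^i$, where $r_{j,\delta}(H)$ is defined relative to $N$ as in Section~\ref{sec:clifford}. Then
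\begin{equation}\label{eq:zeta}
\zeta_H(s)=\sum_jj^{-s}Z_j(q^{-s}).
\end{equation}
The characters counted by $r_{j,q^i}(H)$ are trivial on $N_{2i+\ell_0}$. Take $\rho$ as in Proposition~\ref{prop:allF} and apply Lemma~\ref{lem:moments} to $H/N_{2i+\ell_0}$. By \eqref{eq:I}, for every $g\geq h$,
\begin{multline*}
\sum_jj^{2-2g}Z_j(T)\\
=|H:N|^{1-2g}\sum_{\bx\in(H/N)^{2g}}\ \sum_{i\geq0}I\big(a,m,2i+\ell_0,i,\rho_g(\bx)\big)\,(q^{2h-2}T)^i.
\end{multline*}
The outer sum is finite, and $\rho_g(\bx)$ does not depend on $i$. Moreover, the function $I$ does not depend on $g$. So Lemma~\ref{lem:rational} shows that the right-hand side is rational for every $g\geq h$, with a product of factors $1-q^{a'}T^{b'}$ as a denominator. Letting $g$ run through as many consecutive values as there are divisors $j$, we obtain an invertible Vandermonde system over $\Q$ for the $Z_j(T)$. Hence each $Z_j(T)$ is rational, with a denominator of the same form, and \eqref{eq:zeta} is virtually rational. If $H$ is pro-$p$, every $j$ is a power of $p$.
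\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
There are finitely many split semisimple groups of dimension $d$. Fix a faithful representation over $\Z$ of each. For large $p$ their Lie algebras are perfect. The group $G$ splits over a separable extension $E/F$ of bounded degree, since the Galois group acts on the character lattice of a maximal torus through a finite group of integer matrices of size at most $d$. Restricting the scalars of the chosen representation of $G_E$ embeds $G$ in $\GL_n$ over $F$, with $n$ bounded. Over $\overline F$, this embedding is a sum of $[E:F]$ twists of the chosen representation by automorphisms. Up to conjugacy, there are finitely many possibilities for it, all defined over $\Z$. Hence $G$ is defined in bounded degree, and \emph{i)} follows from Theorem~\ref{thm:main}.

The series \eqref{eq:zeta} converges for large $s$, and diverges at $s=0$ because $H$ is infinite. By Landau's theorem its abscissa is a real pole, hence a real zero of some $1-q^{a'-b's}$. This gives \emph{ii)}.

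For \emph{iii)} we follow \cite{GJK}. By Fatou's lemma, $Z_j(T)$ is a quotient of polynomials over $\Z$ whose denominator has constant term $1$. So it has no pole at $T=q^e$ for $e\in\N$, and its value there is the $p$-adic sum of the series. Thus $\zeta_H(-2)$ is the $p$-adic sum of all the $\chi(1)^2$, which is the $p$-adic limit of $|H:N_\ell|$, namely $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
First consider any family, an integral point $a$ over $F$, and a field $F'$ with the same residue field, where $p$ is large. Apply Lemma~\ref{lem:transfer} with $v=a$ and $w=(\bx,\by)$ to $\Delta$, $I$ and the characteristic functions used for Proposition~\ref{prop:allF}. The resulting point $a'$ is integral and has the same reduction as $a$.

Take $m=1$. By smoothness, $\Gamma/N_\ell=\bG_a(\fo/\fp^\ell)$, and similarly over $F'$. In particular, $\Gamma/N_1$ is the same group $\bG_a(k)$ for both fields. The functions $\Delta$ and $I$ depend on $(\bx,\by)$ only through its image in this group. By lifting such an image to $F'$ and then using Lemma~\ref{lem:transfer}, we see that they are the same functions for $(F,a)$ and $(F',a')$, for all $\ell$ and $i$. Consequently the map $\rho$ of Proposition~\ref{prop:allF} for $F'$ also serves for $F$.

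By \eqref{eq:I}, the right-hand side in Lemma~\ref{lem:moments}, for $H=\Gamma/N_\ell$ and $\delta=q^i$, is now the same for both fields, for every $g\geq h$. By the Vandermonde argument, so are the numbers $r_{j,q^i}(\Gamma/N_\ell)$. Hence
\begin{equation}\label{eq:iso}
\C[\bG_a(\fo/\fp^\ell)]\cong\C[\bG_{a'}(\fo'/\fp'^\ell)]\qquad\text{for all }\ell\geq1.
\end{equation}

In the situation of the theorem, $\bG$ underlies a family over a ring $A=\cO[1/f]$, which we may take to be \'etale over $\Z$. For large $p$ the structure map of $\fo$ gives an integral point $a$. By Hensel's lemma, $a'$ is determined by its reduction, so it is the structure map of $\fo'$.
\end{proof}

\begin{rem}\label{rem:unitary}
The same conclusion holds for the groups $\mathrm{GU}_n$ and $\mathrm{SU}_n$ attached to the unramified quadratic extension of $\fo$, for $p$ large in terms of $n$. Indeed, apply Lemma~\ref{lem:families}\,\emph{i)} to $A_0=\Z[T]$ and the corresponding group for $\Q(\sqrt T)/\Q(T)$. For large $p$, some non-square in $k$ is not a root of $f$. Any lift of it gives an integral point $a$, and both sides of \eqref{eq:iso} are then the group algebras of the unramified unitary groups.
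\end{rem}

\end{document}
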